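\documentclass{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\allowdisplaybreaks

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\e}{\mathbb{E}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\tran}{\mathsf{T}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\risk}{\mathcal{R}}
\newcommand{\fr}{\mathrm{f}}
\newcommand{\wi}{\mathrm{w}}
\newcommand{\eps}{\varepsilon}

\title{Bayesian backfitting in almost linear time\\ for non-Gaussian crossed random effects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
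The theory of scalable computation for crossed random effects has been built
around Gaussian effects. With discrete or multimodal effects the posterior is
not log-concave, and the Gibbs sampler can need exponential time to mix.
We prove that the same sampler draws from the exact joint posterior
at almost linear cost when the data are given to it in random batches.
For $N$ observations on $n$ rows and columns, and any $\delta>0$, the cost is
$O((N+n)n^\delta)$ and the total variation error is below any power of $1/n$.
The effects may have any distributions with bounded support.
The responses may be Gaussian, binary, ordinal or Poisson, at any signal to
noise ratio. We assume that the model is correct and that cells are observed
independently, with arbitrary probabilities of order at most $1/n$.
We also prove that belief propagation finds the posterior marginals to
average accuracy $\epsilon$ in $O(\log(1/\epsilon))$ passes over the data.
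Both results come from a bound on the sum of all posterior covariances
that holds for every design.
\end{abstract}

\section{Introduction}

Ratings data tell us how customer $i$ scored item $j$, for a small and
irregular set of pairs $(i,j)$. A standard model for them gives $Y_{ij}$
the density $f(\,\cdot\mid\eta_{ij})$, where
\begin{equation}\label{eq:model}
\eta_{ij}=x_{ij}^\tran\beta+a_i+b_j,\quad 1\le i\le R,\quad 1\le j\le C,
\end{equation}
and the row effects $a_i$ and column effects $b_j$ are independent and random.
The crossing ties all of the effects together. The computational goal is to
make inferences at a cost close to the number $N$ of observations.

\cite{ghosh} reach that goal for generalized least squares. They show that
backfitting needs $O(1)$ passes over the data under a random model for the
observation pattern. There is related theory for collapsed Gibbs samplers
\citep{prz,psz} and for conjugate gradients \citep{ppz,ks}.
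These guarantees concern Gaussian effects, or the linear systems that
Gaussian effects lead to.

When each customer supplies only a few ratings, the distribution of the
effects remains influential however large $N$ is. If customers fall into
distinct types, then the best linear predictor of $a_i$ is no longer the best
predictor. We then want the posterior distribution under a discrete or
multimodal prior, and that is a much harder object.
With two-point priors it is an Ising ferromagnet with external fields of both signs.
On general graphs, approximating such models is equivalent to approximately
counting independent sets in bipartite graphs \citep{gj}, for which the recent
algorithm of \cite{ly} takes time $\exp(\tilde O(n^{1/3}))$.
Typical data do not remove the difficulty. Adding a constant to every $a_i$
and subtracting it from every $b_j$ leaves the likelihood unchanged.
For Gaussian effects this creates one slow direction, which
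\cite{ghosh} remove by centering. For multimodal effects it creates false
modes that can hold the Gibbs sampler for exponentially long.

In this paper we show that the posterior can nevertheless be sampled at
almost linear cost. Let $n=R+C$. We split the data at random into about $n^\delta$
batches, add them one at a time, and run about $n^\delta$ ordinary Gibbs sweeps after
each one. Our main result, Theorem~\ref{thm:main}, is that for arbitrarily small
$\delta>0$ the output is within any power of $1/n$ of the joint posterior in total
variation. The effect distributions need only have bounded support.
There is no threshold on the noise level or on the mean number of ratings
per customer, and the design need not be balanced or connected.
For those who want only predictions, Theorem~\ref{thm:bp} shows that belief
propagation approaches the posterior marginals at a geometric rate that does
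not depend on $n$.

The reason is special to two factors. After we change the sign of the column
effects, a log-concave likelihood makes every posterior covariance
nonnegative. The sum of those covariances is the posterior variance of the sum
of the effects, and on average that is at most the prior variance, which is $O(n)$.
So a typical effect has bounded total influence on the others.
We upgrade this to geometric decay of influence with distance,
and then to a contraction for the sampler.

Our problem belongs to the family of inference problems on sparse random
graphs. Optimality of belief propagation there is usually reduced to showing that distant
true values in a tree are irrelevant \citep{mns}. \cite{yp} prove this for
symmetric binary labels at every signal strength. \cite{gp} show that it
can fail for four or more labels. Theorem~\ref{thm:tree} proves it, with a
geometric rate, for model~\eqref{eq:model} with arbitrary bounded priors.
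Introducing data gradually is a familiar device \citep{chopin}.
Annealing has been proved to work despite slow worst case mixing by
\cite{hmrw} and \cite{gs26}, among others, and
\cite{eegp} use a related scheme for random field Ising models on lattices.
The closest such result that we know is that of \cite{gsz}. They sample
spin systems on random regular graphs in time $n^2(\log n)^{O(1)}$
in the non-reconstruction regime. Here we need no hypothesis of that kind.
We also use batches so large that successive posteriors are typically almost
mutually singular, and that is what makes the cost almost linear.

The paper proceeds as follows. Section~\ref{sec:missing} gives our assumptions
and Section~\ref{sec:algs} gives the two algorithms.
Section~\ref{sec:positive} proves the covariance bound.
Section~\ref{sec:trees} obtains geometric decay on trees and applies it to
belief propagation. Section~\ref{sec:sampler} proves the main theorem.
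Section~\ref{sec:example} has an example where the Gibbs sampler fails from a
bad start. Section~\ref{sec:discussion} describes what remains open.

\section{Missingness and the posterior}\label{sec:missing}

Let $Z_{ij}=1$ when cell $(i,j)$ is observed. We take the $Z_{ij}$ to be
independent of each other and of the effects, with
\begin{equation}\label{eq:design}
\Pr(Z_{ij}=1)=p_{ij}\le d/n
\end{equation}
for a constant $d\ge2$. There is no lower bound on $p_{ij}$, so the customers
and items may form any pattern of communities. In the model of \cite{ghosh} the
row and column counts grow like powers of $N$. Here their means are bounded.

The effects are independent, with known distributions supported in
$[-B,B]$. These may differ from level to level. The covariates are nonrandom and
$|x_{ij}^\tran\beta|\le B$. We treat $\beta$ as known until
Corollary~\ref{cor:beta}. Given the effects, the responses are independent.
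We assume that $f>0$, that $\log f$ is twice continuously differentiable in
$\eta$, and that for $|\eta|\le3B$,
\begin{equation}\label{eq:lik}
-\kappa_0\le \partial_\eta^2\log f(y\mid\eta)\le0
\quad\text{and}\quad
\sup_{|\eta|\le 3B}\e_\eta\exp\bigl(t|\partial_\eta\log f(Y\mid\eta)|\bigr)<\infty
\quad\text{for all $t$}.
\end{equation}
This covers Gaussian errors of any positive variance, binary and ordinal
responses with logit or probit link, and Poisson responses with log link.
We write $c$ for constants that depend only on $d$, $B$ and $f$, and on any
subscripts shown. They may change from line to line.

It is convenient to regard the rows and columns as the $n$ vertices of a graph,
with an edge for each observed cell. We put
$$\sigma_i=\frac{B+a_i}{2B}\quad\text{for rows, and}\quad
\sigma_j=\frac{B-b_j}{2B}\quad\text{for columns}.$$
Let $P_u$ be the prior of $\sigma_u\in[0,1]$, and let
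$\ell_e(\sigma_u,\sigma_v)$ be the log likelihood from the edge $e=uv$.
The posterior is
\begin{equation}\label{eq:post}
\pi(\mathrm{d}\sigma)\propto\exp\Bigl(\sum_{e=uv}\ell_e(\sigma_u,\sigma_v)\Bigr)
\prod_uP_u(\mathrm{d}\sigma_u).
\end{equation}
Because $\eta_{ij}=x_{ij}^\tran\beta+2B(\sigma_i-\sigma_j)$, we have
\begin{equation}\label{eq:mixed}
0\le\partial_s\partial_t\ell_e(s,t)\le\kappa\equiv\max(1,4B^2\kappa_0).
\end{equation}
Let $\Lambda_e$ be twice the largest absolute first partial derivative of
$\ell_e$ on $[0,1]^2$. It bounds both those derivatives and
$\osc\ell_e=\sup\ell_e-\inf\ell_e$. Given the graph and the true effects, the
$\Lambda_e$ are independent, and~\eqref{eq:lik} gives
\begin{equation}\label{eq:lambda}
\e\bigl(\exp(t\Lambda_e)\mid\text{graph, true effects}\bigr)\le c_t\quad\text{for all $t$}.
\end{equation}

To \emph{tilt} a distribution by $g$ is to multiply it by $\exp(g)$ and
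renormalize. That changes its density by a factor of at most $\exp(\osc g)$ in either direction,
and moves it by at most $\osc g$ in total variation ($\tv$).
We write $\mu(g)$ for the mean of $g$ under $\mu$.

\section{Backfitting algorithms}\label{sec:algs}

\subsection{Sampling in batches}

A \emph{sweep} draws all of the row effects given the column effects, and then
all of the column effects given the row effects. This is the Gibbs sampler, or
Bayesian backfitting in the terminology of \cite{ht}. It consists of $n$
univariate draws. It costs $O(N+n)$ when each prior has a bounded number of
support points, and we quote costs for that case.
For $0<\delta\le1/2$ and $T=\lceil n^\delta\rceil$ our sampler is as follows.
\begin{enumerate}
\item[1)] Assign each observation independently and uniformly to one of $T$ batches.
\item[2)] Draw the effects from their priors.
\item[3)] For $t=1,\dots,T$, run $T$ sweeps using the observations in batches $1,\dots,t$.
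\end{enumerate}
The total cost is $O((N+n)n^{2\delta})$.

\subsection{Leave-one-out updates}

Belief propagation is a deterministic iteration in which each vertex reports
to each neighbor what it has learned from its other neighbors.
Starting with $m^{(0)}=0$, it sets
\begin{equation}\label{eq:bp}
m^{(h+1)}_{u\to v}(s)=\log\int\exp\Bigl(\ell_{vu}(s,t)
+\sum_{w\sim u,\,w\ne v}m^{(h)}_{w\to u}(t)\Bigr)P_u(\mathrm{d}t).
\end{equation}
After $h$ passes, each costing $O(N+n)$, the estimate $\hat\pi_v^{(h)}$ of
the marginal posterior $\pi_v$ is $P_v$ tilted by $\sum_{u\sim v}m^{(h)}_{u\to v}$.

\section{Positive dependence}\label{sec:positive}

Call a distribution \emph{attractive} if it has the form~\eqref{eq:post}, on
any finite graph and with any $P_u$, and~\eqref{eq:mixed} holds.
This class is closed under conditioning on coordinates, deleting edges, and
tilting by bounded functions of single coordinates.
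The FKG inequality says that bounded increasing functions $g$ and $h$ have
$\cov(g,h)\ge0$ under an attractive distribution \citep{kr}.
We use three consequences. Tilting by an increasing function makes the
distribution stochastically larger. Conditional distributions increase
stochastically with the values conditioned on. Finally, if $h$ is increasing and $g$ has
Lipschitz constant $\lambda$, then
\begin{equation}\label{eq:lipcov}
|\cov(h,g(\sigma_u))|\le\lambda\,\cov(h,\sigma_u),
\end{equation}
because $\lambda\sigma_u\pm g(\sigma_u)$ are both increasing.

\subsection{Two copies}

We measure influence along paths with the cluster representation of
\cite{cmr} and \cite{sheffield}. Let $\sigma$ and $\sigma'$ be independent draws from an
attractive distribution, conditioned to equal $\xi$ and $\xi'$ respectively on a
possibly empty set $W$ of vertices. Put $\Delta=\sigma-\sigma'$. For $e=uv$ let
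$$J_e=\ell_e(\sigma_u,\sigma_v)+\ell_e(\sigma'_u,\sigma'_v)
-\ell_e(\sigma_u,\sigma'_v)-\ell_e(\sigma'_u,\sigma_v)$$
and $\phi_e=1-\exp(-\max(J_e,0))$. By~\eqref{eq:mixed},
\begin{equation}\label{eq:phi}
0\le\phi_e\le\min(\theta,\kappa|\Delta_u\Delta_v|)\quad\text{for}\quad\theta=1-\exp(-\kappa).
\end{equation}
For a path $\gamma$ we write $\phi_\gamma=\prod_{e\in\gamma}\phi_e$.
All of our paths are self-avoiding.

\begin{lemma}\label{lem:copies}
If $v\notin W$, then $|\e\Delta_v|\le\sum_\gamma\e\phi_\gamma$, summed over the
paths from $v$ that end on first reaching $W$.
If $\xi=\xi'$, the graph is a tree, and $\gamma$ is the path from $u$ to $v$, then
$\cov(\sigma_u,\sigma_v)=\frac12\e(|\Delta_u\Delta_v|\phi_\gamma)$.
\end{lemma}
\begin{proof}
Condition on all of the unordered pairs $\{\sigma_u,\sigma'_u\}$. Only the
signs of the nonzero $\Delta_u$ outside $W$ remain random. Their probability is
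proportional to the product, over edges with $\Delta_u\Delta_v\ne0$, of
$1+(\exp|J_e|-1)1\{\Delta_u\Delta_v>0\}$.
Now open each edge independently with probability $\phi_e$. Given the open
edges, the signs are constant on each open cluster, and clusters that avoid $W$
have independent fair signs. Thus $\Delta_v$ has conditional mean zero unless an open path
joins $v$ to $W$, which gives the first claim. When $\xi=\xi'$, the product
$\Delta_u\Delta_v$ has conditional mean $|\Delta_u\Delta_v|$ if $\gamma$ is open and zero
otherwise. Its overall mean is $2\,\cov(\sigma_u,\sigma_v)$.
\end{proof}

\subsection{A bound on the total covariance}

The next result holds for every design. \cite{chatterjee} uses the FKG
inequality in a similar way, to control individual covariances by their sum.
Here the model being correct is what bounds the sum.

\begin{theorem}\label{thm:sum}
Fix any graph on $n$ vertices and any sets $W(u)$ of vertices. If the effects
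and responses $Y$ come from the model, then
$$\sum_u\sum_v\e\,\cov(\sigma_u,\sigma_v\mid Y,\sigma_{W(u)})\le\frac n4,$$
and every one of these conditional covariances is nonnegative.
\end{theorem}
\begin{proof}
Nonnegativity is the FKG inequality. Given $Y$, the conditional means of
$\sigma_u$ and $\sigma_v$ are increasing functions of $\sigma_{W(u)}$, and so their covariance is
nonnegative too. By the law of total covariance, the $(u,v)$ term is at most
$\e\,\cov(\sigma_u,\sigma_v\mid Y)$. Those add up to
$\e\,\var(\sum_u\sigma_u\mid Y)\le\var(\sum_u\sigma_u)\le n/4$.
\end{proof}

\section{Convergence on trees}\label{sec:trees}

\subsection{Model for the tree}

Extend $p$ to a symmetric $n\times n$ matrix that vanishes on pairs of rows
and pairs of columns. For $0\le\tau\le1$ we grow a random tree whose vertices
have types in $\{1,\dots,n\}$. The root $o$ has a uniform type, and a vertex of
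type $i$ has a Poisson$(\tau p_{ij})$ number of children of type $j$,
independently. Each vertex gets an independent true effect from the prior of
its type, and each edge gets a response from the model.
Let $\ct_h$ be generations $0,\dots,h$, let $N_k$ be the size of generation $k$,
and let $\ct(v)$ be the part of $\ct_h$ made up of $v$ and its descendants.
By~\eqref{eq:design} we have the following property.
\begin{quote}
(D)\quad Given the generations before $k$, the subtrees $\ct(v)$ in generation $k$ form a
Poisson process. Each parent contributes an intensity of at most $d$ times the
distribution of $\ct_{h-k}$.
\end{quote}
We compute sums over these processes by the Mecke formula
\citep[Chapter 4]{lp}. It says that the expected sum over distinct points is
the integral against the intensity, with the remaining points forming an independent copy
of the process.

The \emph{free} posterior conditions on the tree $\ct_h$ and its responses.
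The \emph{wired} posterior also conditions on the true effects in generation $h$.
Let $\mu_v^\fr$ and $\mu_v^\wi$ be the free and wired posteriors of $\sigma_v$
computed from $\ct(v)$ alone. In either case, the message from $v$ to its parent $w$ is
$m_v(s)=\log\int\exp(\ell_{wv}(s,t))\mu_v(\mathrm{d}t)$,
and $\mu_w$ is the prior tilted by the messages from the children of $w$.
For $w$ before generation $h$, we measure the effect of wiring by
$$\eps_w=\min\Bigl(1,\ \osc\sum_{v\text{ child of }w}(m_v^\wi-m_v^\fr)\Bigr)
\ge\tv(\mu_w^\wi,\mu_w^\fr).$$
Let $\bar\eps_h=\e\eps_o$ in $\ct_h$, and let $\psi_v$ be the Lipschitz
constant of $m_v^\wi-m_v^\fr$. The derivative $m_v'(s)$ is the mean of
$\partial_s\ell_{wv}(s,\cdot)$, a function with oscillation at most $\kappa$,
under $\mu_v$ tilted by $\ell_{wv}(s,\cdot)$. Therefore
\begin{equation}\label{eq:psi}
|m_v'|\le\Lambda_{wv},\qquad\psi_v\le\kappa\eps_v\qquad\text{and}\qquad
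\eps_w\le\sum_{v\text{ child of }w}\psi_v,
\end{equation}
the second of these for $v$ before generation $h$.

We also need the total influence of a generation. For $z$ in $\ct(v)$, let
$I(v,z)=\sup_{s,s'}\e\phi_\gamma$. Here $\gamma$ is the path from $v$ to $z$, and
the two copies come from the free posterior of $\ct(v)$ given $\sigma_v=s$ and
$\sigma_v'=s'$. Let $Q_r(v)$ be the sum of $I(v,z)$ over all $z$ that are $r$
generations below $v$.

\begin{lemma}\label{lem:treesum}
Let $\chi_{k,h}$ be the expected sum of the wired covariances
$\cov(\sigma_o,\sigma_w)$ over $w$ in generation $k$ of $\ct_h$.
Then $\sum_{k<h}\chi_{k,h}\le1/4$.
\end{lemma}
\begin{proof}
Make a graph with $m$ vertices of each type, joining vertices of types $i$ and
$j$ independently with probability $\tau p_{ij}/m$. Apply Theorem~\ref{thm:sum} with $W(u)$
the set of vertices at distance at least $h$ from $u$, and divide by $nm$.
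As $m\to\infty$, the radius $h$ neighborhood of a uniform vertex converges in
total variation to $\ct_h$. All terms are nonnegative, so Fatou's lemma applies.
\end{proof}

\subsection{Updates over $k$ generations}

\begin{lemma}\label{lem:rec}
Let $3\le k<h$. There are random weights $0\le\alpha_v\le\kappa^2\theta^{k-2}$, for $v$ in
generation $k$ of $\ct_h$, such that
\begin{equation}\label{eq:rec}
\eps_o\le\sum_v\alpha_v\eps_v\quad\text{and}\quad
Q_r(o)\le\sum_v\alpha_vQ_{r-k}(v),\quad k\le r\le h.
\end{equation}
For every nonnegative function $F$ of a tree with its effects and responses,
\begin{equation}\label{eq:weights}
\e\sum_v\alpha_vF(\ct(v))\le\bigl(c\,\chi_{k-2,h-1}+c_k\,\bar\eps_{h-k}\bigr)\,\e F(\ct_{h-k}).
\end{equation}
\end{lemma}
\begin{proof}
For $0\le t\le1$, let $\nu_t$ be the posterior from generations $0,\dots,k-1$,
tilted at the parent of each $v$ by $(1-t)m_v^\wi+tm_v^\fr$.
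For a given $v$, let $u$ be its ancestor in generation one, let $w$ be its
parent, and let $\gamma$ be the path from $u$ to $w$. Define
$$\alpha_v=\kappa^2\sup_{t,s,s'}\e(|\Delta_u\Delta_w|\phi_\gamma),$$
for two copies from $\nu_t$ given $\sigma_o=s$ and $\sigma_o'=s'$.
Then $\alpha_v\le\kappa^2\theta^{k-2}$ by~\eqref{eq:phi}.

Under $\nu_t$ the message from $u$ has derivative
$\e(\partial_s\ell_{ou}(s,\sigma_u)\mid\sigma_o=s)$ in $s$. The derivative of that in $t$ is
$$\sum_{v\text{ below }u}\cov\bigl(\partial_s\ell_{ou}(s,\sigma_u),\,
(m_v^\fr-m_v^\wi)(\sigma_w)\mid\sigma_o=s\bigr).$$
Using~\eqref{eq:lipcov} twice, then~\eqref{eq:psi} and Lemma~\ref{lem:copies}, each term
has absolute value at most
$\kappa\psi_v\cov(\sigma_u,\sigma_w\mid\sigma_o=s)\le\alpha_v\eps_v$.
Integrating over $t$ and summing over $u$ gives the first part of~\eqref{eq:rec}.
Next, $\phi_{ou}\phi_\gamma\phi_{wv}\le\kappa^2|\Delta_u\Delta_w|\phi_\gamma$.
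The Markov property at $v$ then gives $I(o,z)\le\alpha_vI(v,z)$ for $z$ in $\ct(v)$,
and the second part follows.

Let $\Gamma_v$ be the wired covariance of $\sigma_u$ and $\sigma_w$ in the tree
$\ct(u)$ with $\ct(v)$ deleted. Let $\Psi_v=\sum_{v'\ne v}\psi_{v'}$, summed
over generation $k$. On the vertices of $\ct(u)$ before generation $k$, each of
the two copies above is a tilt of that wired posterior, with oscillation at most
$\Lambda_{ou}+\Lambda_{wv}+\Psi_v$. We use this and Lemma~\ref{lem:copies} when $\Psi_v\le1$, and we use
$\alpha_v\le\kappa^2$ otherwise, to get
$$\alpha_v\le2\kappa^2\exp(2\Lambda_{ou}+2\Lambda_{wv}+2)\,\Gamma_v+\kappa^2\Psi_v.$$
Neither $\Gamma_v$ nor $F(\ct(v))$ involves the responses on $ou$ and $wv$.
By~\eqref{eq:lambda} we may replace the exponential by a constant when taking expectations.
Property (D), used at $v$ and then at $u$, gives
$\e\sum_v\Gamma_vF(\ct(v))\le d^2\chi_{k-2,h-1}\e F(\ct_{h-k})$.
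It also gives
$\e\sum_v\Psi_vF(\ct(v))\le\kappa d^2\,\e(N_{k-1}^2)\,\bar\eps_{h-k}\,\e F(\ct_{h-k})$.
\end{proof}

\subsection{Geometric bounds}

The first constant in~\eqref{eq:weights} does not depend on $k$.
So Lemmas~\ref{lem:treesum} and~\ref{lem:rec} give a contraction once the free and wired
posteriors are close. To show that they do become close, we raise $\tau$ from
zero in small steps.

\begin{theorem}\label{thm:tree}
There is a $\rho<1$, depending only on $d$, $B$ and $f$, such that in $\ct_h$
$$\e(\eps_o^q)\le c_q\rho^{qh}\quad\text{and}\quad\e(Q_r(o)^q)\le c_q\rho^{qr}$$
for all $\tau\in[0,1]$ and all integers $q\ge1$, $h\ge1$ and $0\le r\le h$.
\end{theorem}
\begin{proof}
Take the constants from~\eqref{eq:weights}. Choose $K\ge3$ with
$\kappa^2\theta^{K-2}\le1/2$ and $c/(4K)\le1/8$. Then choose $\zeta>0$ with
$c_k\zeta\le1/8$ for all $k\le2K$, and put $\rho=2^{-1/(2K)}$.
By Lemma~\ref{lem:treesum}, each $h>2K$ has a $k\in[K,2K]$ with
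$\chi_{k-2,h-1}\le1/(4K)$. Suppose that for some $h_0\ge1$,
\begin{equation}\label{eq:small}
\bar\eps_h\le\zeta\quad\text{for all $h\ge h_0$}.
\end{equation}
Then for $h\ge h_0+2K$ and this choice of $k$,
\begin{equation}\label{eq:quarter}
\alpha_v\le\frac12\quad\text{and}\quad\e\sum_v\alpha_vF(\ct(v))\le\frac14\,\e F(\ct_{h-k}).
\end{equation}
In particular $\bar\eps_h\le\bar\eps_{h-k}/4$, and by induction
\begin{equation}\label{eq:decay}
\bar\eps_h\le2\rho^{h-h_0}\quad\text{for all $h\ge h_0$}.
\end{equation}

We now show that~\eqref{eq:small} holds with a constant $h_0$.
Let $G^\fr$ and $G^\wi$ be the distribution functions of $\mu_o^\fr$ and $\mu_o^\wi$.
Define the risks $\risk_h^\fr(\tau)$ and $\risk_h^\wi(\tau)$ as
$\e\int_0^1G(1-G)\,\mathrm{d}s$ for the corresponding $G$. Their gap is
$$g_h(\tau)=\risk_h^\fr(\tau)-\risk_h^\wi(\tau)=\e\int_0^1(G^\wi-G^\fr)^2\,\mathrm{d}s\le\bar\eps_h.$$
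More information lowers the risk. Thus $\risk^\fr_h$ decreases in $h$, and
by thinning the tree it decreases in $\tau$. By the Markov property
$\risk_h^\wi$ increases in $h$. Hence $g_h$ decreases in $h$.

A small gap implies~\eqref{eq:small}. Let $u$ be a child of the root and write
$\Lambda=\Lambda_{ou}$. The derivative $m_u'(s)$ is a ratio of integrals of two Lipschitz functions
against $\mu_u$, and so
$\psi_u\le\kappa(1+2\Lambda)\exp(\Lambda)\,W_1(\mu_u^\wi,\mu_u^\fr)$,
where $W_1$ is the $L_1$ distance between distribution functions.
Then \eqref{eq:lambda}, \eqref{eq:psi} and (D) give $\bar\eps_{h+1}\le c\sqrt{g_h}$.
It follows that there is a constant $\zeta'>0$ for which $g_h\le\zeta'$
implies~\eqref{eq:small} with $h_0=h+1$. By~\eqref{eq:decay} there is then a constant $h_1$ with
\begin{equation}\label{eq:improve}
g_h(\tau)\le\zeta'\quad\Longrightarrow\quad g_{h+h_1}(\tau)\le\zeta'/2.
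\end{equation}

Next, the wired risk is Lipschitz in $\tau$, uniformly in $h$.
Let the tree grow as $\tau$ increases. Each vertex $w$ before generation $h$
acquires new children, with their subtrees, at rate at most $d$.
A new child tilts the wired posterior by a message $m(\sigma_w)$ with
$|m'|\le\Lambda$, where $\Lambda$ now belongs to the new edge.
By~\eqref{eq:lipcov} this changes $G^\wi(s)$ by at most
$$\frac{|\cov(1\{\sigma_o>s\},\exp m(\sigma_w))|}{\e\exp m(\sigma_w)}
\le\Lambda\exp(\Lambda)\,\cov(1\{\sigma_o>s\},\sigma_w),$$
with moments taken under the old wired posterior.
The integral of this bound over $s$ is $\Lambda\exp(\Lambda)\cov(\sigma_o,\sigma_w)$.
The risk falls by the expected integral of the squared change, which is no larger than that of the absolute change.
Summing over $w$, and using~\eqref{eq:lambda} and Lemma~\ref{lem:treesum}, we find that
$\risk_h^\wi$ falls at a rate of at most $c\sum_{k<h}\chi_{k,h}\le c$. Therefore
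\begin{equation}\label{eq:step}
g_h(\tau')\le g_h(\tau)+c(\tau'-\tau)\quad\text{for $\tau'\ge\tau$}.
\end{equation}
Now $g_1(0)=0$. Alternating~\eqref{eq:step}, in steps of at most $\zeta'/(2c)$,
with~\eqref{eq:improve} reaches any $\tau\le1$ in a bounded number of rounds.
This proves~\eqref{eq:small} with a constant $h_0$.

It remains to bound the moments. Let $X_r$ be either $\eps_o$ in $\ct_r$, or
$Q_r(o)$ in $\ct_{r+r'}$ for a fixed $r'\ge0$. For $r<h_0+2K$ its moments are
bounded, because $\eps_o\le1$ and $Q_r(o)\le N_r$.
For larger $r$, expand the $q$'th power of~\eqref{eq:rec}.
By~\eqref{eq:quarter}, the terms involving just one $v$ contribute at most
$2^{-q-1}\e X_{r-k}^q\le\frac12\rho^{qk}\e X_{r-k}^q$.
In the other terms we use $\alpha_v\le1$. By (D) they contribute at most $c_q$ times
a sum of products of lower moments of $X_{r-k}$, whose orders add up to $q$.
By induction on $q$ that is at most $c_q\rho^{qr}$. Thus
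$$\rho^{-qr}\e X_r^q\le\tfrac12\rho^{-q(r-k)}\e X_{r-k}^q+c_q,$$
and so the left side is bounded uniformly in $r$ and $r'$.
\end{proof}

\subsection{Convergence of belief propagation}

We return to the observed graph, with cell probabilities $\tau p_{ij}$.
The size of its ball of radius $h$ about any vertex is dominated by that of a branching
process with $\mathrm{Bin}(n,d/n)$ offspring. Its $q$'th moment is therefore
at most $c_qd^{qh}$. Given the breadth-first search tree of the ball, the other pairs of
vertices in the ball are edges independently, with probabilities at most $d/n$.

\begin{lemma}\label{lem:bfs}
Consider a rooted tree of depth at most $h$ whose $m$ vertices have distinct types.
Its probability of being the depth $h$ search tree from a uniform vertex is at most
$\exp(dm^2/n)$ times its probability of being $\ct_h$.
\end{lemma}
\begin{proof}
The second probability is $n^{-1}\prod_e(\tau p_e)\exp(-\sum_u\sum_v\tau p_{uv})$.
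Here $e$ runs over the edges of the tree, $u$ over its vertices before generation $h$, and
$v$ over all types. The search tree requires the same edges, and it requires that
$uv$ be absent for every $v$ outside the tree. The omitted terms of the double sum
total at most $dm^2/n$.
\end{proof}

Given the tree, its effects and responses have the same distribution in both settings.

\begin{theorem}\label{thm:bp}
Under the assumptions of Section~\ref{sec:missing}, for every $h\ge1$,
$$\frac1n\sum_v\e\,\tv\bigl(\hat\pi_v^{(h)},\pi_v\bigr)\le c\rho^h+\frac{c\,d^{2h}}n.$$
\end{theorem}
\begin{proof}
Let $m$ be the size of the ball of radius $h$ about $v$. The probability
that $m^2>n/d$ or that the ball has a cycle is at most $2d\,\e(m^2)/n\le cd^{2h}/n$.
Otherwise $\hat\pi_v^{(h)}=\mu_v^\fr$ and $\pi_v=\e(\mu_v^\wi\mid Y,Z)$.
By convexity their distance is at most $\e(\eps_v\mid Y,Z)$.
Now apply Lemma~\ref{lem:bfs} and Theorem~\ref{thm:tree} with $\tau=1$.
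\end{proof}

\section{Convergence of the sampler}\label{sec:sampler}

We follow the plan of \cite{ms}, who combine fast mixing inside a ball with a
small total influence of its boundary. Their influence bound holds for all
boundary values. Ours holds only for typical ones, in the spirit of
\cite{gs21}. We must therefore also show that boundary values stay typical while
the sampler absorbs a batch.

An event is \emph{overwhelmingly likely} if it fails with probability $O(n^{-A})$ for every $A$.
We write $X\prec Y$ if $X\le n^\epsilon Y$ is overwhelmingly likely for every $\epsilon>0$.
This holds when each moment of $X/Y$ is bounded. For instance
$\exp(\Lambda_e)\prec1$, and balls of radius $h$ have size $\prec d^h$.
All of our bounds are uniform over vertices, edges and batches, so by the union
bound they hold for all of them at once.

\subsection{Bounds for neighborhoods}

\begin{lemma}\label{lem:geom}
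Let $L=\lfloor\omega\log n\rfloor$ for a small enough constant $\omega>0$, and let
$D=\delta\log(n)/(20\kappa)$. With probability tending to one, every ball of
radius $L+1$ in the observed graph has at most $n^{\delta/10}$ vertices and at most one
cycle, and the degrees along every path with at most $L$ edges sum to at most $D-1$.
\end{lemma}
\begin{proof}
The size bound holds if $d^L\le n^{\delta/20}$. A ball of that size has two or more
edges outside its search tree with probability at most $(dn^{\delta/5-1})^2=o(1/n)$.
The expected number of paths with $m$ edges is at most $nd^m$. Given that such a path is
present, its degree sum is dominated by $2m+2\,\mathrm{Bin}((m+1)n,d/n)$.
So for any $s>0$, the last claim fails with probability at most $n\,c_s^{L+1}\exp(-sD)$.
Take $s=60\kappa/\delta$ and then take $\omega$ small.
\end{proof}

Call this event $\cg$. Its properties are inherited by subgraphs, and they imply
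that at most $n^{\delta/10}$ edges touch any ball of radius $L$.
From here on we disregard failures that happen outside $\cg$, and we take $n$ to be large.

Fix a stage $t$ of the sampler. The graph of batches $1,\dots,t$ follows our design
model with probabilities $\tau p_{ij}$ for $\tau=t/T$. Until the end of the proof
of Theorem~\ref{thm:main}, $\pi$ denotes the posterior from those batches, and edges
in batch $t$ are called new. Fix a vertex $v$. Let $U$ be its ball of radius
$L$ in this graph, let $\partial U$ be the vertices at distance exactly $L$, and let
$U^\circ=U\setminus\partial U$. Put $F_v(\xi)=\e_\pi(\sigma_v\mid\sigma_{\partial U}=\xi)$.

\subsection{Influence of the boundary}

\begin{lemma}\label{lem:influence}
For any $A$, the following is overwhelmingly likely. There are a set $\Xi$ of
boundary values with $\pi(\sigma_{\partial U}\notin\Xi)\le n^{-A}$, and numbers $M_{vz}\ge0$ with
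$\sum_zM_{vz}\le1/2$, such that
$$|F_v(\xi)-F_v(\xi')|\le\sum_{z\in\partial U}M_{vz}|\xi_z-\xi'_z|\quad\text{for all }\xi,\xi'\in\Xi.$$
\end{lemma}
\begin{proof}
We may increase $\rho$ so that $\theta\le\rho<1$. Choose $\epsilon\in(0,1)$ with
$d^\epsilon\rho^{1-\epsilon}<1$ and put $h_*=\lceil\epsilon L\rceil$.
In the search tree of $U$, let the height $h(y)$ be $L$ minus the depth of $y$.
Let $\eps_y(\xi)$ be $\eps_y$ computed in that tree, with $\xi$ in place of the true
boundary values. Define
$$\Xi=\bigl\{\xi:\eps_y(\xi)\le\rho^{h(y)/2}\text{ for all $y$ with }h(y)\ge h_*\bigr\}.$$
By Lemma~\ref{lem:bfs}, (D) and Theorem~\ref{thm:tree}, the true boundary values
miss $\Xi$ with probability at most $c_qn\sum_{h=h_*}^Ld^{L-h}\rho^{qh/2}$ for every $q$.
The factor $n$ pays for fixing the root. This is smaller than any power of $1/n$.
It also bounds the mean of $\pi(\sigma_{\partial U}\notin\Xi)$ on $\cg$, so Markov's inequality gives the
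first claim. The same results give
\begin{equation}\label{eq:Q}
Q_{h(y)-h_*}(y)\prec\rho^{h(y)-h_*}\quad\text{for all $y$ with }h(y)\ge h_*.
\end{equation}

Let $\gamma$ descend in the tree from $y$ to a vertex $w$ of height $h_*$.
Under the tree posterior the values along $\gamma$ form a Markov chain, whose
step into $u$ is $\mu_u$ tilted by the log likelihood of the edge.
Passing from the free posterior to the boundary $\xi\in\Xi$ multiplies the density of that step by at
most $\exp(\rho^{h(u)/2})$. The product of these factors is at most $2$.
Restoring the one possible extra edge $e$ of $U$ costs a factor of at most
$\exp(\Lambda_e)$. So for two copies from $\pi$, with boundaries $\xi,\xi'\in\Xi$,
\begin{equation}\label{eq:segment}
\e\phi_\gamma\le4\exp(2\Lambda_e)I(y,w)\prec I(y,w),
\end{equation}
where $\Lambda_e=0$ if there is no extra edge.

Now apply Lemma~\ref{lem:copies} with $W=\partial U$. Take a path from $v$ to
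$z\in\partial U$. Its last edge has $\phi\le\kappa|\xi_z-\xi_z'|$.
Let $y$ be the start of its longest final segment that descends in the tree.
If $h(y)>h_*$, then that segment passes through a vertex $w$ of height $h_*$, and
at least $L-h(y)$ edges come before $y$. By~\eqref{eq:phi} and~\eqref{eq:segment} the path
contributes $\prec\theta^{L-h(y)}I(y,w)$ to $M_{vz}$.
If $h(y)\le h_*$, then it contributes at most $\kappa\theta^{L-1}$.
These bounds do not depend on $\xi$ or $\xi'$.

At most two paths end at any $z$. The vertex $y$ is either $v$, or it lies on the
tree path from $v$ to an end of the extra edge, so it has at most $2L+1$ possible values.
A vertex of height at most $h_*$ has $\prec d^{h_*}$ descendants. Using~\eqref{eq:Q} we get
$\sum_zM_{vz}\prec\rho^{L-h_*}d^{h_*}$, which is at most a negative power of $n$.
\end{proof}

\subsection{Effect of one batch}

Let $\lambda_u$ be the sum of $\Lambda_e$ over the new edges at $u$. Let $\pi^+$ and
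$\pi^-$ be $\pi$ tilted by $\pm\sum_u\lambda_u\sigma_u$.
The posterior $\pi^{\mathrm{old}}$ from the first $t-1$ batches has a decreasing density
relative to $\pi^+$ and an increasing one relative to $\pi^-$. Therefore
\begin{equation}\label{eq:sandwich}
\pi^-\preccurlyeq\pi^{\mathrm{old}}\preccurlyeq\pi^+
\end{equation}
in stochastic order. These distributions may be far from $\pi$, but they are
comparable to it on any one ball.

\begin{lemma}\label{lem:local}
It is overwhelmingly likely that the marginals of $\pi^+$ and $\pi^-$ on $U$ have
densities at most $n$ relative to the marginal of $\pi$.
\end{lemma}
\begin{proof}
Given the full graph, at most $n^{\delta/10}$ edges can touch $U$, and each is new with
probability $1/T$. The sum of $\Lambda_e$ over the new ones has moment generating
function at most $(1+c_s/T)^{n^{\delta/10}}=O(1)$ at every $s$. It is thus overwhelmingly
likely to be below $\log(n)/10$. Those edges then change the density by a
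factor of at most $n^{1/5}$. Let $H$ be the graph on the vertices outside $U$, and let
$g=\sum\Lambda_{uu'}(\sigma_u+\sigma_{u'})$, summed over the new edges $uu'$ of $H$.
It remains to bound the effect of tilting by $\pm g$. Note that $\osc g\prec n^{1-\delta}$.

Condition on the ball $U$, on $H$ with its responses and batch labels, and on all true effects.
The pairs $e=wu$ with $w\in\partial U$ and $u\in H$ are still edges independently,
with probabilities at most $d/n$. We reveal them and their responses one at a time.
Let $\pi_H$ be the posterior from $H$ alone.
The density that we want, at $\sigma_U$, is proportional to the ratio of two means of
$\prod_e\exp\ell_e(\sigma_w,\sigma_u)$, with the product over the pairs that are edges.
One mean is under $\pi_H$ tilted by $\pm g$ and the other is under $\pi_H$.
Write each as a product over $e$ of the mean of $\exp\ell_e$, after tilting by the earlier $\ell_{e'}$.

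For any pair $e=wu$, let $\mu_e^\pm$ be $\pi_H$ tilted by
$\pm(g+\sum\Lambda_{e'}\sigma_{u'})$, summed over the earlier edges $e'=w'u'$.
Put $r_e=\mu_e^+(\sigma_u)-\mu_e^-(\sigma_u)$, which is known before $e$ is revealed.
Whatever $\sigma_U$ is, both distributions used for the factor $e$ lie stochastically between
$\mu_e^-$ and $\mu_e^+$. Their marginals at $u$ are therefore within $r_e$ in $W_1$.
The logs of the two factors differ by at most
$$X_e=\min\bigl(\Lambda_e,\ \Lambda_e\exp(\Lambda_e)r_e\bigr).$$
Put $X_e=0$ if $e$ is not an edge. The density is at most $\exp(2\sum_eX_e)$.
By~\eqref{eq:lambda}, the mean of $\exp(sX_e)$ given the past is at most $1+c_sr_e/n$. Hence
\begin{equation}\label{eq:supermart}
\e\exp\Bigl(s\sum_eX_e-\frac{c_s}n\sum_er_e\Bigr)\le1\quad\text{for all $s>0$}.
\end{equation}

Let $\mu^\pm$ be defined like $\mu_e^\pm$, using all of the revealed edges, and let
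$S=\sum_{u\in H}\sigma_u$. By monotonicity $\sum_er_e\le|U|(\mu^+(S)-\mu^-(S))$.
Let $\bar S$ be the prior mean of $S$. By Hoeffding's inequality for the prior,
$\pi_H(|S-\bar S|>n^{1-\delta/3})$ has mean at most $2\exp(-2n^{1-2\delta/3})$.
It is therefore overwhelmingly likely to be below $\exp(-n^{1-2\delta/3})$.
The tilts that define $\mu^\pm$ have oscillation $\prec n^{1-\delta}$, and so then
$\mu^+(S)-\mu^-(S)\le3n^{1-\delta/3}$. This gives
$n^{-1}\sum_er_e\le3n^{\delta/10-\delta/3}\to0$.
Since $s$ in~\eqref{eq:supermart} is arbitrary, $\sum_eX_e\le\log(n)/4$ is
overwhelmingly likely. The full density is then at most $n^{1/5}n^{1/2}\le n$.
\end{proof}

\subsection{Mixing inside a ball}

The next proof is the cutwidth argument of \cite{bkmp}, adapted to our sweeps.

\begin{lemma}\label{lem:mix}
Suppose that $\cg$ holds, and fix any $A$. From any starting point,
$T_0=\lceil n^{\delta/2}\rceil$ sweeps that update only $U^\circ$ come within
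$n^{-A}$ in total variation of the conditional posterior of $\sigma_{U^\circ}$ given the other values.
\end{lemma}
\begin{proof}
List the $m\le n^{\delta/10}$ vertices of $U^\circ$ in depth-first order on the search tree.
At most $D$ edges join an initial segment of this list to the rest of it.
Take independent $\sigma$ and $\sigma'$ from the conditional posterior, and exchange
their coordinates one at a time in this order. By~\eqref{eq:mixed}, each intermediate pair has density at
most $\exp(\kappa D)$ relative to the original pair. Changing the neighbors of $u$
changes the full conditional density of $\sigma_u$ by a factor of at most $\exp(\kappa D)$.
Writing $\var(g)=\frac12\e(g(\sigma)-g(\sigma'))^2$ and applying the Cauchy--Schwarz inequality
to the $m$ exchanges gives
\begin{align*}
\var(g)&\le m\exp(2\kappa D)\sum_u\e\,\var(g\mid\sigma_{-u})\\
&\le n^{3\delta/10}\bigl(\Vert g-\Pi_1g\Vert^2+\Vert g-\Pi_2g\Vert^2\bigr).
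\end{align*}
Here $\Pi_1$ and $\Pi_2$ are the $L_2$ projections that average over the rows and over the columns.
A half sweep applies one of them to the density of the chain.
Each half sweep after the first therefore multiplies the variance of that density by at most
$1-n^{-3\delta/10}$.

By~\eqref{eq:mixed}, $\ell_e(s,t)$ is within $\kappa$ of
$\ell_e(s,0)+\ell_e(0,t)-\ell_e(0,0)$. It follows that the target and the distribution after one
sweep are both within a factor $\exp(cn^{\delta/10})$ of the same product distribution.
After $T_0$ sweeps the variance of the density is at most $\exp(cn^{\delta/10}-n^{\delta/5})$.
\end{proof}

\subsection{Asymptotic bound for the total variation}

\begin{theorem}\label{thm:main}
Let the assumptions of Section~\ref{sec:missing} hold, and fix $\delta\in(0,1/2]$ and $A>0$.
Let $\tilde\pi$ be the distribution of the output of the sampler in Section~\ref{sec:algs},
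given the data and the batches. Let $\pi_{\mathrm{all}}$ be the posterior from all of the data. Then
$$\Pr\bigl(\tv(\tilde\pi,\pi_{\mathrm{all}})\le n^{-A}\bigr)\to1$$
as $n\to\infty$, uniformly over the cell probabilities, the effect distributions, the covariates and $\beta$.
\end{theorem}
\begin{proof}
With probability tending to one, $\cg$ holds, as do the conclusions of
Lemmas~\ref{lem:influence}, \ref{lem:local} and~\ref{lem:mix} for every vertex and stage.
Fix a stage and let $\mathcal{K}$ be the transition kernel of one sweep.

We use the censoring argument of \cite{pw}. Gibbs updates preserve stochastic order.
Suppose that $\nu$ has an increasing density $h$ relative to $\pi$. After an update at $u$ the
density is $\e_\pi(h\mid\sigma_{-u})$, which is still increasing. The mean of an increasing $g$ falls by
$\e_\pi\cov(g,h\mid\sigma_{-u})\ge0$. It follows that the distributions
$\nu_s=\pi^+\mathcal{K}^s$ have increasing densities, that they decrease stochastically in $s$, and
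that omitting updates can only make them stochastically larger.

The marginal density of $\nu_s$ on $U$ is increasing. The event $E$ that it exceeds $n$ is then an
increasing event, so $\nu_s(E)\le\pi^+(E)\le n\pi(E)$ by Lemma~\ref{lem:local}.
This forces $\pi(E)=0$. Hence $\nu_s(\sigma_{\partial U}\notin\Xi)\le n^{1-A}$ for every $s$.

Let $r_s=\max_v(\nu_s(\sigma_v)-\pi(\sigma_v))$. Omit all updates outside $U^\circ$ for $T_0$ sweeps.
By Lemma~\ref{lem:mix},
$$\nu_{s+T_0}(\sigma_v)-\pi(\sigma_v)\le\nu_s(F_v)-\pi(F_v)+n^{-A}.$$
Since $\pi\preccurlyeq\nu_s$, we can couple draws from them in coordinatewise order.
Lemma~\ref{lem:influence} then gives
$$\nu_s(F_v)-\pi(F_v)\le\sum_zM_{vz}\bigl(\nu_s(\sigma_z)-\pi(\sigma_z)\bigr)+2n^{1-A}.$$
Thus $r_{s+T_0}\le r_s/2+3n^{1-A}$. Because $T/T_0$ grows like $n^{\delta/2}$, we get
$r_{T-1}\le7n^{1-A}$. The same argument, with the order reversed, applies to $\pi^-$.

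By~\eqref{eq:sandwich}, both $\pi^{\mathrm{old}}\mathcal{K}^{T-1}$ and $\pi$ lie between
$\pi^-\mathcal{K}^{T-1}$ and $\pi^+\mathcal{K}^{T-1}$. Coupling each in order with the upper one produces
draws with $\e\Vert\sigma-\sigma'\Vert_1\le21n^{2-A}$.
By~\eqref{eq:mixed}, the row updates of the last sweep can be coupled to differ with probability at
most $\kappa n\Vert\sigma-\sigma'\Vert_1$. If they agree, then so can the column updates. Therefore
$\tv(\pi^{\mathrm{old}}\mathcal{K}^T,\pi)\le21\kappa n^{3-A}$.

The sampler starts exactly at the prior, and Markov kernels do not increase total variation.
Adding over the $T\le n$ stages gives $\tv(\tilde\pi,\pi_{\mathrm{all}})\le21\kappa n^{4-A}$.
This completes the proof because $A$ was arbitrary.
\end{proof}

Le Cam's device of rounding lets us plug in an estimate of $\beta$.

\begin{corollary}\label{cor:beta}
Let the covariates be bounded and of fixed dimension, with $|x_{ij}^\tran\beta'|\le B$ for all $\beta'$ in a
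neighborhood of $\beta$. Let $\hat\beta=\beta+O_p(n^{-1/2})$ be computed from the same data, and
rounded to a grid of spacing $n^{-1/2}$. Then Theorem~\ref{thm:main} holds when the sampler
and the posterior both use $\hat\beta$.
\end{corollary}
\begin{proof}
With probability as close to one as we like, $\hat\beta$ lies in a nonrandom set of $O(1)$ grid
points $\beta'=\beta+O(n^{-1/2})$. Let $E$ be the event that the total variation bound fails when we use $\beta'$.
Theorem~\ref{thm:main} gives $\Pr_{\beta'}(E)\to0$. By~\eqref{eq:lik}, the Kullback--Leibler divergence
of $\Pr_\beta$ from $\Pr_{\beta'}$ is at most
$\frac12\kappa_0\sum_{ij}p_{ij}(x_{ij}^\tran(\beta-\beta'))^2=O(1)$.
Hence $\Pr_\beta(E)\le O(1)/\log(1/\Pr_{\beta'}(E))\to0$.
\end{proof}

\section{Example: a bad starting point}\label{sec:example}

Theorem~\ref{thm:main} cannot be obtained from a bound on the mixing time. Take $R=C=n/2$ and
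$p_{ij}=d/n$. Let $a_i$ and $-b_j$ be Bernoulli$(0.01)$, and let $Y_{ij}$ be $a_i+b_j$ plus standard
Gaussian noise.

\begin{proposition}
Let $d$ be a large enough constant. With probability tending to one, the Gibbs sampler using all of
the data has a starting point from which, after $\lfloor\exp(n/2)\rfloor$ sweeps, it is still at total variation
distance $1-o(1)$ from the posterior.
\end{proposition}
\begin{proof}
Call a side high if more than half of its effects are nonzero. Let $E_2$ be the set of states with both sides high and
$E_1$ the set with exactly one side high. A state in $E_1$ has $|a_i+b_j|=1$ in at least half of all
cells. For large $d$, the following three bounds hold with probability tending to one.
First, by Chernoff's inequality and a union bound over $2^n$ states, every state in $E_1$ has at least $dn/10$ observed cells of that kind.
Second, the true state has at most $dn/100$ of them. Third, since $N\le dn/2$, the inner product of the noise with
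$(a_i+b_j)$ over the observed cells is at most $n\sqrt d$ for every state.

The log likelihood of a state, minus that of the state with all effects nonzero, is
$\sum_{ij}Z_{ij}\bigl(Y_{ij}(a_i+b_j)-(a_i+b_j)^2/2\bigr)$. On $E_1$ this is at most
$dn/100+n\sqrt d-dn/20\le-dn/30$. Therefore
$\pi(E_1)/\pi(E_2)\le100^n\exp(-dn/30)\le\exp(-n)$.

Start the chain from $\pi$ conditioned on $E_2$. After any number of half sweeps, it is in $E_1$ with probability at most
$\exp(-n)$. It cannot leave $E_2$ without visiting $E_1$. So from some starting point it stays in $E_2$ for
$\exp(n/2)$ sweeps with probability $1-o(1)$. Finally, $\e\,\pi(E_2)$ is the prior probability of $E_2$, which tends to zero.
\end{proof}

\section{Discussion}\label{sec:discussion}

For two crossed factors on a sparse random design, the shape of the effect distributions creates no gap
between what is statistically optimal and what can be computed at almost linear cost.
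False modes exist, but a sampler that meets the data gradually is very unlikely to enter them.
The constants in our proofs do not depend on the effect distributions beyond their range.
They are large, and we have not studied how many batches are needed at practical sample sizes.

Theorem~\ref{thm:sum} holds for every design, while Theorems~\ref{thm:bp} and~\ref{thm:main} use the
tree-like neighborhoods that~\eqref{eq:design} provides. We do not know whether the batched sampler
succeeds in polynomial time on every design. Our proofs also leave out unbounded effects and designs whose mean row or column counts
grow with $n$. In the latter case uncentered sweeps are slow even for Gaussian effects \citep{prz}, so some form of
centering would be needed as well.

The assumption that the data come from the model is used in an essential way, to bound a posterior variance by a
prior one. Corollary~\ref{cor:beta} allows an estimated $\beta$, but we have not treated unknown effect distributions or
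informative missingness. Having just two factors is also essential to the argument. With three, no choice of signs makes all
of the interactions attractive. It would be interesting to know whether non-Gaussian effects can make that problem
computationally hard on typical data.

\begin{thebibliography}{}

\bibitem[Berger et~al.(2005)]{bkmp}
Berger, N., Kenyon, C., Mossel, E., and Peres, Y. (2005).
Glauber dynamics on trees and hyperbolic graphs.
{\em Probability Theory and Related Fields}, 131:311--340.

\bibitem[Chatterjee(2015)]{chatterjee}
Chatterjee, S. (2015).
Absence of replica symmetry breaking in the random field Ising model.
{\em Communications in Mathematical Physics}, 337:93--102.

\bibitem[Chayes et~al.(1998)]{cmr}
Chayes, L., Machta, J., and Redner, O. (1998).
Graphical representations for Ising systems in external fields.
{\em Journal of Statistical Physics}, 93:17--32.

\bibitem[Chopin(2002)]{chopin}
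Chopin, N. (2002).
A sequential particle filter method for static models.
{\em Biometrika}, 89:539--552.

\bibitem[El~Alaoui et~al.(2023)]{eegp}
El~Alaoui, A., Eldan, R., Gheissari, R., and Piana, A. (2023).
Fast relaxation of the random field Ising dynamics. arXiv:2311.06171.

\bibitem[Galanis and \v{S}tefankovi\v{c}(2026)]{gs26}
Galanis, A. and \v{S}tefankovi\v{c}, D. (2026).
Low-temperature sampling via equilibrium disagreements. arXiv:2611.08416.

\bibitem[Galanis et~al.(2026)]{gsz}
Galanis, A., \v{S}tefankovi\v{c}, D., and Zhang, X. (2026).
Simulated annealing and non-reconstruction for general spin systems on random regular graphs.
arXiv:2612.35408.

\bibitem[Gheissari and Sinclair(2021)]{gs21}
Gheissari, R. and Sinclair, A. (2021).
Low-temperature Ising dynamics with random initializations. arXiv:2106.11296.

\bibitem[Ghosh et~al.(2022)]{ghosh}
Ghosh, S., Hastie, T., and Owen, A.~B. (2022).
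Backfitting for large scale crossed random effects regressions.
{\em The Annals of Statistics}, 50:560--583. arXiv:2007.10612.

\bibitem[Goldberg and Jerrum(2007)]{gj}
Goldberg, L.~A. and Jerrum, M. (2007).
The complexity of ferromagnetic Ising with local fields.
{\em Combinatorics, Probability and Computing}, 16:43--61.

\bibitem[Gu and Polyanskiy(2023)]{gp}
Gu, Y. and Polyanskiy, Y. (2023).
Uniqueness of BP fixed point for the Potts model and applications to community detection.
arXiv:2303.14688.

\bibitem[Hastie and Tibshirani(2000)]{ht}
Hastie, T. and Tibshirani, R. (2000).
Bayesian backfitting. {\em Statistical Science}, 15:196--223.

\bibitem[Huang et~al.(2024)]{hmrw}
Huang, B., Mohanty, S., Rajaraman, A., and Wu, D.~X. (2024).
Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses.
arXiv:2411.09075.

\bibitem[Karlin and Rinott(1980)]{kr}
Karlin, S. and Rinott, Y. (1980).
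Classes of orderings of measures and related correlation inequalities. I.
{\em Journal of Multivariate Analysis}, 10:467--498.

\bibitem[K\"undig and Sigrist(2025)]{ks}
K\"undig, P. and Sigrist, F. (2025).
Scalable Krylov subspace methods for generalized mixed-effects models with crossed random effects.
arXiv:2505.09552.

\bibitem[Last and Penrose(2017)]{lp}
Last, G. and Penrose, M. (2017).
{\em Lectures on the Poisson Process}. Cambridge University Press.

\bibitem[Liu and Yin(2026)]{ly}
Liu, J. and Yin, Y. (2026).
Approximating \#BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657.

\bibitem[Mossel et~al.(2016)]{mns}
Mossel, E., Neeman, J., and Sly, A. (2016).
Belief propagation, robust reconstruction and optimal recovery of block models.
{\em The Annals of Applied Probability}, 26:2211--2256.

\bibitem[Mossel and Sly(2013)]{ms}
Mossel, E. and Sly, A. (2013).
Exact thresholds for Ising--Gibbs samplers on general graphs.
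{\em The Annals of Probability}, 41:294--328.

\bibitem[Pandolfi et~al.(2024)]{ppz}
Pandolfi, A., Papaspiliopoulos, O., and Zanella, G. (2024).
Conjugate gradient methods for high-dimensional GLMMs. arXiv:2411.04729.

\bibitem[Papaspiliopoulos et~al.(2020)]{prz}
Papaspiliopoulos, O., Roberts, G.~O., and Zanella, G. (2020).
Scalable inference for crossed random effects models. {\em Biometrika}, 107:25--40.

\bibitem[Papaspiliopoulos et~al.(2021)]{psz}
Papaspiliopoulos, O., Stumpf-F\'etizon, T., and Zanella, G. (2021).
Scalable Bayesian computation for crossed and nested hierarchical models. arXiv:2103.10875.

\bibitem[Peres and Winkler(2013)]{pw}
Peres, Y. and Winkler, P. (2013).
Can extra updates delay mixing?
{\em Communications in Mathematical Physics}, 323:1007--1016.

\bibitem[Sheffield(2005)]{sheffield}
Sheffield, S. (2005). {\em Random Surfaces}. Ast\'erisque 304.

\bibitem[Yu and Polyanskiy(2022)]{yp}
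Yu, Q. and Polyanskiy, Y. (2022).
Ising model on locally tree-like graphs: uniqueness of solutions to cavity equations.
arXiv:2211.15242.

\end{thebibliography}

\end{document}
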